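\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Kb}{\overline K}
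\newcommand{\kb}{\overline k}
\newcommand{\Pig}{\Pi^{\mathrm g}}

\title{Determinants of Tate classes over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Tate conjecture predicts that the poles of the zeta function of a smooth projective variety over a finite field are accounted for by algebraic cycles. We prove, for every such variety and in every codimension, that the determinant of the space of Tate classes is motivated in the sense of Andr\'e. It follows that the Lefschetz standard conjecture implies the Tate conjecture whenever at most one cycle is missing. In particular, it implies the full Birch and Swinnerton-Dyer conjecture for all abelian varieties of analytic rank one over global function fields. The main new ingredient is a continuity theorem for motivated classes that depend on a Frobenius element. We prove it using L.~Lafforgue's theorem, and apply it to the lift of Frobenius to a spin group.
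\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a finite field $k=\mathbb F_q$ of characteristic $p$. Fix a prime $\ell\ne p$, and let $F$ denote the geometric Frobenius. For $r\ge0$, let
\[
T^r(X)\subseteq M^r(X)\subseteq H^{2r}(X_{\kb},\overline{\mathbb Q}_\ell(r))
\]
be the eigenspace and the generalized eigenspace of $F$ for the eigenvalue $1$. The order of the pole of $\zeta(X,s)$ at $s=r$ is $\dim M^r(X)$. Tate conjectured that $M^r(X)$ is spanned by algebraic cycles, and Artin and Tate predicted the leading coefficient at $s=1$ for a surface \cite{Tate}. Milne and Ramachandran proved formulas for the leading coefficient under a semisimplicity hypothesis \cite{MR}. Mondal \cite{Mon} then found an unconditional formula for its $p$-adic size, in terms of $F$-gauges and his stable Bockstein characteristic. What separates such a cohomological formula from the Artin--Tate conjecture is the existence of cycles. This is not known in general even when a single class is missing.

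In this paper we construct that class as a \emph{motivated} class. These classes, introduced by Andr\'e \cite{And96}, are the ones obtained from algebraic cycles when one is also allowed to invert the hard Lefschetz isomorphisms (Definition~\ref{def:mot}). If $N\subseteq H^{2r}(X)$ has dimension $m$, we view $\det N=\bigwedge^mN$ as a line in $H^{2rm}(X^m)$. We prove the following, with no hypothesis on $X$.

\begin{theorem}\label{main}
The lines $\det M^r(X)$ and $\det T^r(X)$ are spanned by motivated classes. Consequently, if $T^r(X)$ contains a hyperplane spanned by numerically independent algebraic cycles, then every class in $T^r(X)$ is motivated.
\end{theorem}

Let $B_p$ denote Grothendieck's standard conjecture of Lefschetz type for smooth projective varieties over $\overline{\mathbb F}_p$ and $\ell$-adic cohomology. It is equivalent to the assertion that motivated classes are algebraic.

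\begin{theorem}\label{conseq}
Assume $B_p$.
\begin{enumerate}
\item For all $X$ and $r$, the order of the pole of $\zeta(X,s)$ at $s=r$ never exceeds by exactly one the rank of the group of codimension $r$ cycles modulo numerical equivalence.
\item For all $X$, the group $\Br(X)[\ell^\infty]$ does not have corank one.
\item Let $A$ be an abelian variety over a global field $K$ of characteristic $p$. Suppose that $\rank A(K)\ge\ord_{s=1}L(A,s)-1$, or that $\Sha(A)[\ell^\infty]$ has corank at most one. Then $\Sha(A)$ is finite and the full Birch and Swinnerton-Dyer conjecture holds for $A$. In particular, this is so if the analytic rank or the $\ell^\infty$-Selmer corank is at most one.
\end{enumerate}
\end{theorem}

We do not prove $B_p$. Thus Theorem~\ref{conseq} is conditional, and we obtain no new unconditional case of the Tate conjecture. The content of the theorem is that the analogue of the theorem of Gross--Zagier and Kolyvagin, for all abelian varieties over function fields and for cycles of any codimension, follows from a conjecture that mentions neither Frobenius nor zeta functions.

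\begin{remark}
Andr\'e \cite{And06b} proved that Tate classes on abelian varieties over finite fields are linear combinations of motivated classes. By Milne's theorem \cite{Mil} and the Hodge conjecture for CM abelian varieties, a proof of which appears in the recent preprint \cite{OAI}, they are in fact algebraic. These arguments rest on CM lifts, which are not available for general varieties.
\end{remark}

\begin{remark}
For elliptic curves of analytic rank one, the conclusion of Theorem~\ref{conseq}(3) is known unconditionally, through Heegner points on Drinfeld modular curves; see \cite{Ulm,Qiu}. For a general abelian variety no such parametrization is known. The cycles of Yun--Zhang \cite{YZ} on moduli of shtukas suggest that in higher rank the determinant of the Selmer group is the accessible object.
\end{remark}

\begin{remark}
Let $X\subset\mathbb P^3$ be a smooth surface of even degree $d\ge4$. Its primitive cohomology is an orthogonal space of odd dimension, so $1$ or $-1$ is an eigenvalue of $F$ on it. Suppose that these eigenvalues have total multiplicity one, which is the typical case. Theorem~\ref{main}, applied over $\mathbb F_{q^2}$, shows that the eigenvector is motivated. Under $B_p$, the surface $X_{\kb}$ therefore contains a curve whose class is not a multiple of the hyperplane class.
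\end{remark}

Here is an outline of the proof. Suppose that $F$ lies in $\mathrm{SO}(V)$, and lift it to the spin group. The action of the lift on a half-spin representation determines a tensor in $\bigwedge^\bullet V$, one of whose components generates the determinant of the generalized $1$-eigenspace. If the eigenvalues of $F$ are distinct, this tensor is a combination of products of Frobenius projectors. In a family with large monodromy, it is therefore motivated at most closed points. Theorem~\ref{cont} shows that it is then motivated at \emph{every} point, including points where the family degenerates. The reason is that, by Lafforgue's theorem, the half-spin local system occurs in the cohomology of a second family. The Frobenius endomorphisms of that family provide a reproducing kernel, by Schur orthogonality. Finally, we exhibit $M^r(X)$ in a degeneration of hypersurface sections.

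Several ideas are borrowed. The transport of motivated classes in families is Andr\'e's deformation principle \cite{And96,And06a}. We prove the form that we need by a limit of Lefschetz operators, in the spirit of de Cataldo--Migliorini \cite{dCM}. Section~\ref{sec:trace} is a variant, with parameters, of T.~Saito's results on traces of correspondences over local fields \cite{Sai}. Spin lifts of monodromy go back to Deligne \cite{DelK3}, and traces of Frobenius on Clifford modules are used by Liu--Wang \cite{LW} to describe special cycles on shtukas.

\subsection*{Notations and conventions}
\begin{enumerate}
\item We put $E=\overline{\mathbb Q}_\ell$ and $H^i(X)=H^i(X_{\kb},E)$. Smooth projective varieties are equidimensional, but need not be connected. Tate twists are omitted when the Galois action plays no role. An \emph{algebraic} class is an $E$-linear combination of classes of cycles over $\kb$. By averaging, an $F$-invariant algebraic class is a combination of cycles over $k$.
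\item We write $k_e$ for the extension of $k$ of degree $e$, and $N_{[1]}$ for the generalized $1$-eigenspace of Frobenius on $N$.
\item The letter $C$ denotes a smooth projective geometrically connected curve over $k$, with function field $K$, and $U\subset C$ is a dense open subset. We put $\Pi=\pi_1(U,\Kb)$ and $\Pig=\pi_1(U_{\kb},\Kb)$. If $T\to U$ is smooth and projective, then $\Pig$ acts semisimply on $H^*(T_{\Kb})$ \cite[3.4.13]{Del}. We denote by $\Av$ the equivariant projector onto the $\Pig$-invariants.
\end{enumerate}

\section{Motivated classes and parallel transport}

We recall the basic notions, and then show how to move motivated classes along a curve. For an ample class $L$, let $\Lambda_L$ be the operator of degree $-2$ that completes $L$ and the degree operator to an $\mathfrak{sl}_2$-triple. It exists by the hard Lefschetz theorem \cite[4.1.1]{Del}.

\begin{definition}\label{def:mot}
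The \emph{motivated} classes form the smallest collection of graded $E$-subalgebras of the $H^*(X)$, for $X$ smooth and projective over $\kb$, that contains the algebraic classes and the classes $\Lambda_L\in H^*(X\times X)$, and is stable under pullback and pushforward. A \emph{motive} is the image of a motivated idempotent. Morphisms of motives are motivated maps.
\end{definition}

These are the $E$-linear combinations of Andr\'e's motivated cycles. The K\"unneth projectors and the inverses of the hard Lefschetz isomorphisms are polynomials in $L$ and $\Lambda_L$ \cite[1.4.4]{Kle}, so they are motivated. Each generalized eigenspace of $F$ is a motive, since its projector is a polynomial in $F$. If $\dim X=d$, the dual of $M^r(X)$ is $M^{d-r}(X)$. Hard Lefschetz equips $H^{2r}(X)(r)$ and $M^r(X)$ with a motivated, $F$-invariant, nondegenerate symmetric form.

\begin{definition}
A motive $N$ of even degree is \emph{orientable} if $\det N$ is isomorphic to the unit motive, up to twist.
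\end{definition}

Duals of orientable motives are orientable, and so is $N\oplus N^\vee$ for any $N$. If two of $N$, $N'$ and $N\oplus N'$ are orientable, so is the third. If $N$ has a nondegenerate motivated form, then it is orientable exactly when $\det N$ is spanned by a motivated class.

\begin{lemma}\label{eta}
Let $g:Z\to C$ be a morphism, with $Z$ smooth and projective. Let $\eta\in\End H^*(Z)$ be the cup product with the class of a geometric fibre.
\begin{enumerate}
\item Restriction identifies $H^*(Z)/\ker\eta$ with the geometric monodromy invariants in $H^*(Z_{\Kb})$.
\item There is a motivated $a\in\End H^*(Z)$ with $\eta a\eta=\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\dim Z$. By the decomposition theorem \cite[5.3.8, 5.4.5]{BBD}, the complex $Rg_*E[n]$ on $C_{\kb}$ is a sum of shifts of simple perverse sheaves. For the constant one, $\eta$ maps $H^{-1}$ isomorphically onto $H^1$. The others have cohomology only in degree $0$. This proves (1). It also shows that
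\[
H^*(Z)/\ker\eta,\qquad \ker\eta/\im\eta,\qquad\im\eta
\]
are the sums of the groups $H^{-1}$, $H^0$ and $H^1$, respectively, of the perverse cohomology sheaves. By the relative hard Lefschetz theorem \cite[5.4.10]{BBD}, an ample class $L$ satisfies hard Lefschetz on these three spaces, with middle degrees $n-1$, $n$ and $n+1$.

Choose a graded splitting $H^*(Z)=H_0\oplus H_1\oplus H_2$ with $H_2=\im\eta$ and $H_1\oplus H_2=\ker\eta$. Write $L=L_0+L_1+L_2$, where $L_iH_j\subseteq H_{i+j}$. Let $\Lambda_0$ be the $\mathfrak{sl}_2$-partner of $L_0$ on each $H_j$. Let $\eta'$ be the inverse of $\eta:H_0\to H_2$, extended by zero. Since $L_0$ commutes with $\eta$, the operator $L_0+\eta$ satisfies hard Lefschetz on $H^*(Z)$, with partner $\Lambda_0+\eta'$.

For $s\in E^\times$, let $\delta_s$ act on $H_j$ by $s^j$. Then
\[
\delta_s(L+s^{-2}\eta)\delta_s^{-1}=L_0+\eta+sL_1+s^2L_2.
\]
The partner $\Lambda(s)$ of the right side is a rational function of $s$, regular at $0$. If $t=s^{-2}$ is a positive integer, then $L+t\eta$ is ample, and
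\[
\eta\Lambda_{L+t\eta}\eta=\eta\delta_s^{-1}\Lambda(s)\delta_s\eta=s^2\eta\Lambda(s)\eta .
\]
So $\eta\Lambda(s)\eta$ lies in the linear space $\{\eta a\eta: a\text{ motivated}\}$ for infinitely many $s$. Hence so does $\eta\Lambda(0)\eta=\eta$.
\end{proof}

\begin{proposition}\label{transport}
Let $T\to U$ be smooth and projective. There are a smooth projective $k$-variety $Z$ and a cycle $c$ on $Z\times_kT$, with rational coefficients, such that the induced map $c_*:H^*(Z)\to H^*(T_{\Kb})$ has the following property. If $y\in U(\kb)$, and $\xi\in H^*(T_y)\simeq H^*(T_{\Kb})$ is motivated, then $\Av(\xi)=c_*\alpha$ for some motivated $\alpha$.
\end{proposition}

\begin{proof}
We may assume that $T$ is connected. By de Jong's theorem \cite{dJ96}, there are a smooth projective $Z$ mapping to $C$ and an alteration $\pi:Z_U\to T$ over $U$, of degree $e$ say. Let $c$ be $1/e$ times the graph of $\pi$. The trace $R\pi_*E\to E$ induces a map $H^*(Z_{\Kb})\to H^*(T_{\Kb})$ satisfying the projection formula, and $c_*$ factors through it.

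By Lemma~\ref{eta}(1), some $\beta\in H^*(Z)$ restricts to $\pi^*\Av(\xi)$. Then $c_*\beta=\Av(\xi)$. For every $\gamma\in H^*(Z)$ we have
\[
\int_Z\gamma\cup\eta\beta=e\int_{T_y}c_*\gamma\cup\Av(\xi)=e\int_{T_y}c_*\gamma\cup\xi,
\]
where the last equality holds because $c_*\gamma$ is invariant. Thus $\eta\beta$ is the image of $e\xi$ under the transpose of the algebraic correspondence $c|_{Z\times T_y}$. In particular it is motivated. Put $\alpha=a\eta\beta$, with $a$ as in Lemma~\ref{eta}(2). Then $\alpha$ is motivated and $\eta(\alpha-\beta)=0$. By Lemma~\ref{eta}(1), $c_*\alpha=c_*\beta$.
\end{proof}

\section{Traces at a boundary point}\label{sec:trace}

The family furnished by Lafforgue's theorem may have bad reduction at the point that interests us. In this section we show that taking a trace against Frobenius is nevertheless an algebraic operation.

\begin{notation}\label{not:local}
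Let $x\in C(k)$ lie outside $U$. Fix a decomposition group at $x$, with inertia group $I$, and a lift $\sigma$ of the geometric Frobenius. For a smooth morphism $Y\to C$, not necessarily proper, local acyclicity gives a map
\[
\rho:H^*(Y_{\Kb})\to H^*(Y_x).
\]
It is compatible with products and equivariant for the decomposition group. If $T\to U$ is smooth and projective, let $e_i$ be the projector of $H^*(T_{\Kb})$ onto the largest subspace of $H^i(T_{\Kb})$ on which $I$ acts unipotently. This subspace is canonically a direct summand, and $e_i$ commutes with $\sigma$. For $u\in\End H^*(T_{\Kb})$, put
\[
\tau(u)=\sum_i(-1)^i\tr(e_i\sigma u).
\]
\end{notation}

\begin{proposition}\label{trace}
Let $b:Y\to C$ be smooth, let $f:T\to U$ be smooth and projective, and let $c$ be a cycle on $Y_U\times_UT\times_UT$. Let $c_{\Kb}\in H^*(Y_{\Kb})\otimes\End H^*(T_{\Kb})$ be its class. Then $(\rho\otimes\tau)(c_{\Kb})\in H^*(Y_x)$ is algebraic.
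\end{proposition}

\begin{proof}
We use the categories $\mathrm{DM}_c(-,\mathbb Q)$ of constructible motives, with the following properties \cite{CD16,CD19}. They are stable under the six operations, and the $\ell$-adic realization commutes with these. On a smooth variety, $\operatorname{Hom}(\mathbf 1,\mathbf 1(a)[2a])$ is the rational Chow group in codimension $a$. Every object of $\mathrm{DM}_c(k,\mathbb Q)$ is dualizable. It also carries a Frobenius endomorphism, which realizes to $F$ (see \cite{Kah}).

Let $j:U\to C$ and $i:x\to C$ be the inclusions. We may assume that $c$ has pure codimension. It then defines a morphism
$b^*f_*\mathbf 1\to b^*f_*\mathbf 1(a)[2a]$ over $Y_U$, for some $a$. Put $\chi=i^*j_*f_*\mathbf 1\in\mathrm{DM}_c(k,\mathbb Q)$. Applying $i^*j_*$ and smooth base change, we get a morphism
\[
\chi|_{Y_x}\longrightarrow\chi|_{Y_x}(a)[2a].
\]
Compose it with the Frobenius of $\chi$ and take the categorical trace. This gives an element $z\in\mathrm{CH}^a(Y_x)_{\mathbb Q}$, whose class we now compute.

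Let $\lambda$ be a linear form on $H^{2a}(Y_x)$. The nearby cycles of $b^*Rf_*E$ form the constant complex $R\Gamma(T_{\Kb})$, with its action of $I$. Therefore $c$ and $\lambda$ determine an endomorphism $u$ of $R\Gamma(T_{\Kb})$ in the derived category of $I$-modules. On cohomology, $u=(\lambda\rho\otimes1)(c_{\Kb})$. The realization of $\chi$ is $R\Gamma(I,R\Gamma(T_{\Kb}))$, and $\lambda(z)$ is the trace of $F\circ R\Gamma(I,u)$ on it. With $H^i=H^i(T_{\Kb})$, the Hochschild--Serre spectral sequence gives
\[
\lambda(z)=\sum_i(-1)^i\Big(\tr\big(\sigma u\mid (H^i)^I\big)-\tr\big(\sigma u\mid (H^i)_I(-1)\big)\Big).
\]
The logarithm of monodromy gives an exact sequence
\[
0\to(H^i)^I\to e_iH^i\to e_iH^i(-1)\to(H^i)_I(-1)\to0,
\]
compatible with $\sigma$ and $u$. Hence $\lambda(z)=(1-q)\tau(u)$. The other K\"unneth components of $c_{\Kb}$ involve endomorphisms of nonzero degree, on which $\tau$ vanishes. So $(\rho\otimes\tau)(c_{\Kb})$ is the class of $z/(1-q)$.
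\end{proof}

\section{A continuity theorem}

We need the following consequence of Lafforgue's proof of the Langlands correspondence \cite[Th\'eor\`eme VI.9 and its proof]{Laf}.

\begin{theorem}[L.~Lafforgue]\label{laf}
Let $S$ be a continuous $E$-representation of $\Pi$ that is irreducible on $\Pig$ and has determinant of finite order. After shrinking $U$, there are a smooth projective $T\to U$ and an integer $i$ such that $S|_{\Pig}$ is a constituent of $H^i(T_{\Kb})$.
\end{theorem}

Indeed, Lafforgue finds a twist of $S\boxtimes S^\vee$ in the compactly supported cohomology of a finite type moduli space of shtukas over $U\times U$. Restriction to a general slice shows that $S|_{\Pig}$ occurs in the compactly supported cohomology of a variety over $K$. By excision and alterations, it then occurs in the cohomology of a smooth projective variety over a finite extension of $K$. One returns to $K$ by a Frobenius twist for the inseparable part of the extension, and by composing the structure map for the separable part.

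\begin{theorem}\label{cont}
Keep Notation~\ref{not:local}. Let $Y\to C$ be smooth, and projective over $U$. Suppose that $Y_x$ is open in a smooth projective $k$-variety $\overline Y_x$. Let $S$ be as in Theorem~\ref{laf}, with $I$ acting unipotently, and let
\[
\theta:\End(S)\to H^{2a}(Y_{\Kb})(a)
\]
be a $\Pi$-equivariant linear map. For $g\in\Pi$, write $\theta(g)=\theta(g|_S)$. Assume that there is a dense open subset $\Omega\subseteq\Pi$ such that, for every Frobenius element $F_y\in\Omega$ at a closed point $y$, the class $\theta(F_y)$ is motivated on the geometric fibre at $y$. Then $\rho(\theta(\sigma))$ is the restriction of a motivated class on $\overline Y_x$.
\end{theorem}

\begin{proof}
Shrink $U$ and choose $T$ and $i$ as in Theorem~\ref{laf}. Put $H=H^i(T_{\Kb})$, and let $\mu>0$ be the multiplicity of $S|_{\Pig}$ in $H$. Apply Proposition~\ref{transport} to $T'=Y_U\times_UT\times_UT$, obtaining $Z$ and $c$. Let $A\subseteq H^*(T'_{\Kb})$ be the image under $c_*$ of the motivated classes on $Z$. For $g\in\Pi$, put
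\[
\varphi(g)=\theta(g)\otimes g^{-1}|_H\ \in\ H^{2a}(Y_{\Kb})\otimes\End(H)\subseteq H^*(T'_{\Kb}).
\]

Suppose that $g=F_y\in\Omega$. Then $g^{-1}|_H$ is a polynomial in the Frobenius endomorphism of $T_y$. So $\varphi(g)$ is motivated on the fibre at $y$, and $\Av\varphi(g)\in A$. By the Chebotarev density theorem these elements $g$ are dense in $\Pi$. Since $A$ is closed, we conclude that
\begin{equation}\label{allg}
\Av\varphi(g)\in A\quad\text{for all }g\in\Pi .
\end{equation}

The Zariski closure of the image of $\Pig$ in $\mathrm{GL}(S)\times\mathrm{GL}(H)$ is reductive. Let $\int dh$ denote the normalized bi-invariant functional on its coordinate ring, and put
\[
\gamma=\int\varphi(h\sigma)\,dh .
\]
This is a linear combination of values of $\varphi$. It is $\Pig$-invariant, because $\varphi$ is equivariant for conjugation and $h'h\sigma h'^{-1}=h'h(\sigma h'^{-1}\sigma^{-1})\sigma$. So \eqref{allg} gives $\gamma=c_*\alpha$, with $\alpha$ motivated.

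Apply Proposition~\ref{trace} to the smooth morphism $Z\times_kY\to C$ and the cycle $c$. We obtain an algebraic class on $Z\times Y_x$. Extend it to $Z\times\overline Y_x$ by taking closures, and apply the resulting correspondence to $\alpha$. This shows that $\rho((1\otimes\tau)\gamma)$ is the restriction of a motivated class.

It remains to compute
\[
(1\otimes\tau)\gamma=(-1)^i\int\theta(h\sigma)\,\tr(e_ih^{-1}\mid H)\,dh .
\]
Since $I$ acts unipotently on $S$, the projector $e_i$ is the identity on the $S$-isotypic part of $H$. By Schur orthogonality, the other isotypic parts do not contribute, and
\[
\int h|_S\,\tr(e_ih^{-1}\mid H)\,dh=\frac{\mu}{\dim S}\,\mathrm{id}_S .
\]
Hence $(1\otimes\tau)\gamma$ is a nonzero multiple of $\theta(\sigma)$.
\end{proof}

\section{The spin lift of Frobenius}

We now apply Theorem~\ref{cont} to a half-spin representation.

\begin{proposition}\label{spin}
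Let $Y\to C$ and $\overline Y_x$ be as in Theorem~\ref{cont}, with $Y\to C$ of relative dimension $2r$. Let $V\subseteq H^{2r}(Y_{\Kb})(r)$ be a subrepresentation of $\Pi$ on which the cup product is nondegenerate. Write $V=M\oplus M^\perp$, where $M$ is the generalized $1$-eigenspace of $\sigma$. Assume the following.
\begin{enumerate}
\item The numbers $\dim V\ge4$ and $m=\dim M$ are even.
\item The Zariski closure of the image of $\Pig$ contains $\mathrm{SO}(V)$.
\item The group $I$ acts unipotently on $V$.
\item For every $y\in U(\kb)$, the subspace $V_y\subseteq H^{2r}(Y_y)$ is a motive.
\end{enumerate}
Then there is $\beta\in\bigwedge^mV$, with nonzero component in $\det M$, such that $\rho^{\otimes m}(\beta)$ is the restriction of a motivated class on $(\overline Y_x)^m$.
\end{proposition}

\begin{proof}
We may assume that $m\ge2$. The eigenvalues of $\sigma$ other than $\pm1$ come in inverse pairs. So (1) shows that $\sigma$ acts through $\mathrm{SO}(V)$. Let $S$ be a half-spin representation of $\mathrm{Spin}(V)$.

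\smallskip\noindent\textit{Step 1: lifting the monodromy.}
Let $\Gamma\subseteq\mathrm O(V)$ be the image of $\Pi$. The preimage $\widetilde\Gamma$ of $\Gamma\cap\mathrm{SO}(V)$ in $\mathrm{Spin}(V)$ is a profinite group. Choose an open normal subgroup $\widetilde N$ of $\widetilde\Gamma$, no element of which has the eigenvalue $-1$ on $S$. It maps isomorphically onto its image $N$. Choose also a lift $\widetilde\sigma\in\widetilde\Gamma$ of $\sigma$.

Let $\Pi_1$ be the preimage of $N$ in $\Pig$. Then $\Pi'=\Pi_1\rtimes\overline{\langle\sigma\rangle}$ is open in $\Pi$. The choices of $\widetilde N$ and $\widetilde\sigma$ define a continuous lift $\Pi'\to\mathrm{Spin}(V)$. Since $\sigma\in\Pi'$, the corresponding cover of $C$ has a $k$-point above $x$. Replacing $C$ by this cover preserves the hypotheses and does not change the conclusion.

Thus we may assume that $\Pi$ acts on $S$. This representation has trivial determinant, and by (2) it is irreducible on $\Pig$. By (3), each element of $I$ acts on $S$ as $\pm1$ times a unipotent operator. The sign is $+$ by the choice of $\widetilde N$.

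\smallskip\noindent\textit{Step 2: applying continuity.}
As $m$ is even, $\bigwedge^mV$ embeds in the even Clifford algebra, and so acts on $S$. Define an equivariant map $\theta:\End(S)\to\bigwedge^mV$ by
\[
\langle\theta(u),w\rangle=\tr(uw\mid S)\qquad\Big(w\in\textstyle\bigwedge^mV\Big).
\]
We view its target inside the cohomology of the $m$-th fibre power of $Y$.

Let $\Omega$ be the set of elements of $\Pi$ with distinct eigenvalues on $V$. It is open, and it is dense by (2). Let $F_y\in\Omega$. Then $V$ has a hyperbolic basis $(v_j,v_j^*)_j$ of eigenvectors. The lift of $F_y$ lies in the corresponding maximal torus of $\mathrm{Spin}(V)$, so this torus fixes $\theta(F_y)$. Hence $\theta(F_y)$ is a linear combination of exterior products of the bivectors $v_j\wedge v_j^*$.

Now $v_j\otimes v_j^*$ is the projector onto an eigenline of $F_y$ in $V$. It is the composite of a projector onto $V_y$ with a polynomial in Frobenius, and so is motivated by (4). Thus $\theta(F_y)$ is motivated, and Theorem~\ref{cont} applies to $\beta=\theta(\sigma)$.

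\smallskip\noindent\textit{Step 3: the component in $\det M$.}
Write $\widetilde\sigma=\widetilde u\,\widetilde\sigma'$, with $\widetilde u\in\mathrm{Spin}(M)$ unipotent and $\widetilde\sigma'\in\mathrm{Spin}(M^\perp)$. For a suitable labelling of the half-spin representations,
\[
S=(S_M^+\otimes S^+_{M^\perp})\oplus(S_M^-\otimes S^-_{M^\perp}).
\]
Some generator $w$ of $\det M$ acts on $S_M^\pm$ by $\pm1$. Let $\lambda_j^{\pm1}$ be the eigenvalues of $\sigma$ on $M^\perp$. Then
\[
\langle\beta,w\rangle=2^{m/2-1}\Big(\tr(\widetilde\sigma'\mid S^+_{M^\perp})-\tr(\widetilde\sigma'\mid S^-_{M^\perp})\Big)
=\pm2^{m/2-1}\prod_j\big(\lambda_j^{1/2}-\lambda_j^{-1/2}\big).
\]
This is nonzero, because no $\lambda_j$ equals $1$.
\end{proof}

\section{The determinant of the space of Tate classes}

In this section we prove Theorem~\ref{main}. The essential statement is the following.

\begin{theorem}\label{orient}
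For every smooth projective $X$ over a finite field and every $r$, the motive $M^r(X)$ is orientable.
\end{theorem}

We argue by induction on $r$, over all finite subfields of $\kb$ at once. The case $r=0$ is clear. Fix $r\ge1$, and assume the theorem in codimension less than $r$.

If $e$ is a sufficiently large prime, replacing $k$ by $k_e$ does not change the spaces $M^j$ of any of finitely many given varieties. We call such an extension \emph{harmless}, and we will make finitely many of them in succession. They allow us to use the following form of the Chebotarev density theorem.

\begin{lemma}\label{cheb}
Let $\mathcal S$ be smooth and geometrically connected over $k$. Let $\Omega\subseteq\pi_1(\mathcal S)$ be an open subset that is stable under conjugation and meets every coset of $\pi_1(\mathcal S_{\kb})$. For all large $e$, some point of $\mathcal S(k_e)$ has its Frobenius in $\Omega$.
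\end{lemma}

\begin{proof}
By the compactness of $\mathrm{Gal}(\kb/k)$, we may shrink $\Omega$ so that it is pulled back from a finite quotient. The claim then follows from the Lang--Weil estimates, applied to the twists of the corresponding cover.
\end{proof}

\begin{lemma}\label{reduce}
It suffices to show that $M^r(W)$ is orientable when $W$ is geometrically connected of dimension $2r+1$ and $b_{2r}(W)$ is even.
\end{lemma}

\begin{proof}
We may assume that $X$ is connected. Let $k'$ be its field of constants. Restriction to one geometric component is an isomorphism of motives from $M^r(X/k)$ to $M^r(X/k')$. So we may assume that $X$ is geometrically connected.

If $\dim X<2r+1$, take the product with a projective space. This adds summands $M^j(X)$ with $j<r$, which are orientable. If $\dim X>2r+1$, take a smooth linear section $W$ of dimension $2r+1$, after a harmless extension. Restriction $M^r(X)\to M^r(W)$ is bijective by weak Lefschetz, and its inverse is motivated by hard Lefschetz. Finally, blowing up a rational point of $W$ adds a unit motive to $M^r(W)$ and changes the parity of $b_{2r}(W)$.
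\end{proof}

Fix such a $W$ and a projective embedding of it. For a smooth hypersurface section $Y\subset W$, let $V(Y)$ be the orthogonal complement of $H^{2r}(W)(r)$ in $H^{2r}(Y)(r)$. By hard Lefschetz,
\[
H^{2r}(Y)=H^{2r}(W)\oplus V(Y)
\]
as motives. We use the following theorem of Deligne and Katz, which holds in every characteristic (\cite[4.4.1]{Del} and \cite[\S2.2]{Katz}). For all sufficiently large degrees, the geometric monodromy group of the family of all smooth hypersurface sections of that degree is Zariski dense in $\mathrm O(V(Y))$. Choose $a$ so large that this holds in degrees $a$ and $2a$, with $\dim V(Y)\ge4$.

If $Y$ has degree $2a$, then
\begin{equation}\label{even}
\dim V(Y)\ \text{ is even.}
\end{equation}
Indeed, $\dim V(Y)=b_{2r}(Y)-b_{2r}(W)$, and $b_{2r}(Y)$ has the parity of the Euler characteristic $\int_Wc(W)[Y]/(1+[Y])$. This is even because $[Y]$ is divisible by $2$.

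\begin{construction}\label{degen}
We make three choices, each after a harmless extension.

First, choose smooth sections $X_1=\{f_1=0\}$ and $X_2=\{f_2=0\}$ of degree $a$, meeting transversally in $D$, such that $1$ is not an eigenvalue of $F$ on $V(X_1)$ or on $V(X_2)$. The condition on eigenvalues defines a nonempty Zariski open subset of the orthogonal group. So Lemma~\ref{cheb} allows us to choose $X_1$, and then $X_2$. We obtain isomorphisms of motives
\begin{equation}\label{Xi}
M^r(X_1)\simeq M^r(W)\simeq M^r(X_2).
\end{equation}

Second, choose a form $g$ of degree $2a$ such that $B=D\cap\{g=0\}$ is smooth of dimension $2r-2$ and
\begin{equation}\label{parity}
\dim M^{r-1}(B)\equiv\dim M^r(W)\pmod 2 .
\end{equation}
To see that this is possible, note that
\[
(-1)^{\dim M^{r-1}(B)}=\det\big(-F\mid H^{2r-2}(B)(r-1)\big).
\]
A Lefschetz pencil of sections of $D$ of degree $2a$ has a singular member, and the local monodromy there contains a reflection (see \cite[XV, XVII]{SGA7} and \cite[4.2]{Del}). So the determinant character of the family of all $B$ is geometrically nontrivial. By Lemma~\ref{cheb}, both signs occur.

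Third, choose forms $h_1,h_2$ of degree $2a$ such that the family
\begin{equation}\label{family}
f_1f_2+tg+t^2h_1+t^3h_2=0
\end{equation}
over the $t$-line is generically smooth and has the same geometric monodromy group as the universal family. This holds for general $(h_1,h_2)$, for the following reason. Let $\mathcal S$ be the space of forms with smooth zero locus on $W$. The Frattini subgroup of the monodromy group is open, so it defines a finite connected \'etale cover $\widetilde{\mathcal S}$ of $\mathcal S_{\kb}$. It suffices that the pullback of $\widetilde{\mathcal S}$ to our curve be irreducible. For distinct nonzero $t$ and $t'$, the values of \eqref{family} at $t$ and $t'$ are affine coordinates on the space of pairs $(h_1,h_2)$. Hence the fibre square, over that space, of the family of pulled back covers is birational to $\widetilde{\mathcal S}\times\widetilde{\mathcal S}\times\mathbb A^2$. It is irreducible, so the generic pulled back cover is geometrically irreducible.
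\end{construction}

Take $C=\mathbb P^1$ and $x=0$. Along $t=0$, the total space of \eqref{family} is singular exactly on $B$, where it has ordinary double points in the transverse direction. Blowing up the divisor $X_2$ gives a strictly semistable model near $x$. Its special fibre is $X_1\cup_D\widetilde X_2$, where $\widetilde X_2$ is the blowup of $X_2$ along $B$. Let $Y$ be the locus where this model is smooth over $C$. Then $Y_x$ is the complement of the two copies of $D$ in
\[
\overline Y_x=X_1\sqcup\widetilde X_2 .
\]
Let $j:Y_x\to\overline Y_x$ be the inclusion. Put $V=V(Y_{\Kb})$, and let $M\subseteq V$ be the generalized $1$-eigenspace of $\sigma$.

The normal bundles of $D$ in $X_1$ and in $\widetilde X_2$ are $\mathcal O(a)$ and $\mathcal O(-a)$. By hard Lefschetz on $D$, in each component the Gysin map followed by restriction is an isomorphism of motives $H^{2r-2}(D)\to H^{2r}(D)$. Let $P\subseteq H^{2r}(\overline Y_x)(r)$ be the kernel of restriction to the two copies of $D$. We obtain a decomposition of motives
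\begin{equation}\label{split}
H^{2r}(\overline Y_x)(r)=P\oplus\ker j^*,\qquad\ker j^*\simeq H^{2r-2}(D)(r-1)^{\oplus2}.
\end{equation}

\begin{lemma}\label{limit}
The group $I$ acts unipotently on $V$. There are an orthogonal decomposition of motives $P_{[1]}\simeq N\oplus M^r(W)$ and a linear isomorphism $\iota:M\to N$ such that $j^*\iota=\rho$ on $M$.
\end{lemma}

\begin{proof}
We use the weight spectral sequence of a strictly semistable family (see \cite{RZ,Sai}). It shows that $I$ acts unipotently and that $H^{2r}(Y_{\Kb})(r)$ has weights in $\{-1,0,1\}$. The part of weight at most $0$ comes from the cohomology of the special fibre. The graded piece of weight $0$ is the middle cohomology of
\[
H^{2r-2}(D)(r-1)\to H^{2r}(\overline Y_x)(r)\to H^{2r}(D)(r).
\]
By \eqref{split}, this middle cohomology is $P$. So we get an isometry $\iota$ from the generalized $1$-eigenspace of $\sigma$ in $H^{2r}(Y_{\Kb})(r)$ onto $P_{[1]}$. On classes coming from the special fibre, $\rho$ is restriction to $Y_x$. Hence $j^*\iota=\rho$.

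On the subspace $M^r(W)$, the map $\iota$ is pullback to $\overline Y_x$ followed by projection to $P$. It is therefore motivated. It is an isometry for the Lefschetz form of $W$, whose inverse is motivated, so its adjoint is a motivated retraction. The kernel $N$ of this retraction is $\iota(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{orient}]
By the blowup formula, $M^r(\widetilde X_2)\simeq M^r(X_2)\oplus M^{r-1}(B)$. Combining this with \eqref{Xi}, \eqref{split} and Lemma~\ref{limit}, we obtain an isomorphism of motives
\begin{equation}\label{relation}
N\oplus M^r(W)\oplus M^{r-1}(D)^{\oplus2}\simeq M^r(W)^{\oplus2}\oplus M^{r-1}(B).
\end{equation}
By \eqref{parity}, the number $m=\dim N=\dim M$ is even. Together with \eqref{even}, Construction~\ref{degen} and Lemma~\ref{limit}, this verifies the hypotheses of Proposition~\ref{spin}. We get $\beta\in\bigwedge^mV$, with nonzero component $\beta_1\in\det M$, and a motivated class $\xi$ on $(\overline Y_x)^m$ that restricts to $\rho^{\otimes m}(\beta)$. Applying K\"unneth projectors, we may assume that $\xi\in H^{2r}(\overline Y_x)^{\otimes m}$.

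Let $e$ be the motivated projector of $H^{2r}(\overline Y_x)(r)$ onto $P_{[1]}$ given by \eqref{split}. The maps $\rho$ and $j^*$ commute with the projections onto generalized $1$-eigenspaces. So $e^{\otimes m}\xi$ and $\iota^{\otimes m}\beta_1$ both restrict to $\rho^{\otimes m}\beta_1$ on $(Y_x)^m$. Since $j^*$ is injective on $P$, they are equal. Thus $\det N$ is spanned by a motivated class, and $N$ is orientable.

By the inductive hypothesis, $M^{r-1}(D)$ and $M^{r-1}(B)$ are orientable. Taking determinants in \eqref{relation} now gives $\det M^r(W)\simeq\det N$. We conclude by Lemma~\ref{reduce}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{orient}, the line $\det M^r(X)$ has a motivated generator $v$. On $M^r(X)$, the operator $\log F$ is a polynomial in $F$, and it is skew for the Lefschetz form. So $\omega(z,z')=\langle(\log F)z,z'\rangle$ is a motivated alternating form, with radical $T^r(X)$. Let $2s$ be its rank. The contraction of $v$ with $\omega^{\wedge s}$ is a motivated generator of $\det T^r(X)$.

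Now let $z_1,\dots,z_{t-1}$ be numerically independent cycles that span a hyperplane of $T^r(X)$. Choose algebraic classes $w_j$ with $z_i\cdot w_j=\delta_{ij}$. Contract a motivated generator of $\det T^r(X)$ with $w_1,\dots,w_{t-1}$. The result is a nonzero motivated class in $T^r(X)$ that is orthogonal to every $w_j$. Together with the $z_i$, it spans $T^r(X)$.
\end{proof}

As a by-product, $B_p$ turns out to be equivalent to a case of the Tate conjecture for motives of rank one.

\begin{corollary}
The conjecture $B_p$ holds if and only if, for every smooth projective $X$ over $\overline{\mathbb F}_p$ and every $i$, the line $\det H^i(X)$ is spanned by an algebraic class.
\end{corollary}

\begin{proof}
We first show that $\det H^i(X)$ is always motivated. For odd $i$, it is spanned by a power of the inverse of the symplectic Lefschetz form. For $i=2r$, choose a finite field of definition over which $-1$ is not an eigenvalue of $F$ on $H^{2r}(X)(r)$. Then $H^{2r}(X)\simeq M^r(X)\oplus N\oplus N^\vee$ for some motive $N$, and Theorem~\ref{orient} applies.

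Conversely, let $d=\dim X$ and $i\le d$, and suppose that $\det H^i(X)$ has an algebraic generator $v$. The form $\psi(z,z')=\int L^{d-i}zz'$ on $H^i(X)$ is algebraic and nondegenerate. By Cramer's rule, $\psi^{-1}$ is a nonzero multiple of the contraction of $v\otimes v$ with $b_i(X)-1$ copies of $\psi$. So the inverse of $L^{d-i}$ is algebraic with coefficients in $E$. As invertibility is a Zariski open condition, some cycle with rational coefficients induces an isomorphism $H^{2d-i}(X)\to H^i(X)$. This implies $B_p$ by \cite[2.9]{Kle}.
\end{proof}

\section{Surfaces and abelian varieties}

We now deduce Theorem~\ref{conseq}. For a smooth quasi-projective $k$-variety $\mathcal S$, put
\[
Q(\mathcal S)=\operatorname{coker}\big(\Pic(\mathcal S)\otimes E\to H^2(\mathcal S)(1)_{[1]}\big).
\]
Suppose that $X$ is projective. Numerically trivial divisors are torsion in $\NS(X)$, so $M^1(X)=(\NS(X)\otimes E)\oplus Q(X)$ as Frobenius modules. By the Kummer sequence, $\dim Q(X)^F$ is the corank of $\Br(X)[\ell^\infty]$.

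\begin{lemma}\label{av}
For every abelian variety $A$ over $K$, there is a smooth projective $k$-variety $X$ such that
\[
\dim Q(X)=\ord_{s=1}L(A,s)-\rank A(K),\qquad\dim Q(X)^F=\operatorname{corank}\Sha(A)[\ell^\infty].
\]
\end{lemma}

\begin{proof}
The Frobenius module $Q(\mathcal S)$ does not change when $\mathcal S$ is replaced by a dense open subset. Indeed, restriction is surjective on $\Pic$. On $H^2(-)(1)$, its kernel is spanned by the deleted divisors, and its cokernel has positive weights. Moreover, $Q$ is invariant under finite universal homeomorphisms, and $Q(\mathcal S/G)=Q(\mathcal S)^G$ for a free action of a finite group $G$.

Extend the dual $A^t$ to an abelian scheme $\mathcal A\to U$, with $U$ affine. By de Jong's equivariant alterations \cite[5.13, 5.15]{dJ97}, there is a smooth projective $Z$ with a faithful action of a finite group $G$, such that $k(Z)^G$ is purely inseparable over $k(\mathcal A)$. Let $R$ be a smooth complete intersection threefold over $k$ on which $G$ acts freely; it exists by \cite{Ser} and \cite{Poo}. Put $X=(Z\times R)/G$. Since $H^1(R)=0$ and $H^2(R)$ is spanned by the hyperplane class,
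\[
Q(X)=Q(Z)^G=Q(\mathcal A).
\]

The Leray sequence expresses $H^2(\mathcal A)(1)$ as an extension of $H^2(A^t_{\Kb})(1)^{\Pig}$ by $H^1(U_{\kb},V_\ell A)\otimes E$. By the isogeny and semisimplicity theorems of Zarhin and Mori (see \cite[XII]{MB}), the generalized $1$-eigenspace of the former is $\NS(A^t)\otimes E$. Therefore
\[
Q(\mathcal A)=\big(H^1(U_{\kb},V_\ell A)\otimes E\big)_{[1]}\big/\big(A(K)\otimes E\big).
\]
The numerator has dimension $\ord_{s=1}L(A,s)$, and its invariants form the rational $\ell$-adic Selmer group. The denominator is a direct summand as a Frobenius module, because Poincar\'e duality induces the nondegenerate height pairing on it. For these facts see \cite{Sch}. Both formulas follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conseq}]
(1) Let $m=\dim M^r(X)$, and suppose that the cycles modulo numerical equivalence have rank $m-1$. Then $M^r(X)$ is the sum of $m-1$ unit motives and a motive of rank one. By Theorem~\ref{orient}, the latter is also a unit motive. So, under $B_p$, both $M^r(X)$ and its dual $M^{\dim X-r}(X)$ consist of algebraic classes. On these spaces $F$ is unipotent and of finite order, hence trivial. They are therefore spanned by cycles over $k$, and the rank is $m$. This is a contradiction.

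(2) If the corank were one, then $\NS(X)\otimes E$ would be a hyperplane in $T^1(X)$. By Theorem~\ref{main} and $B_p$, all of $T^1(X)$ would be algebraic, which is a contradiction.

(3) Apply (1) or (2) to the variety $X$ of Lemma~\ref{av}. In either case $Q(X)^F=0$, so $\Sha(A)[\ell^\infty]$ is finite. By the theorem of Kato--Trihan \cite{KT}, finiteness at one prime implies that $\Sha(A)$ is finite and that the full Birch and Swinnerton-Dyer conjecture holds.
\end{proof}

\begin{remark}
Let $X$ be a geometrically connected surface whose zeta function has a pole of order at most $\rank\NS(X)+1$ at $s=1$. Under $B_p$, the Tate conjecture holds for $X$, and hence so does the Artin--Tate conjecture. The comparison of the syntomic invariant $\mu_{\mathrm{syn}}(X,1)$ with the Brauer group in \cite[\S7]{Mon} then applies to $X$.
\end{remark}

The method cannot go beyond determinants in its present form. Any tensor $\theta(\sigma)$ arising from a representation of $\mathrm{Spin}(V)$ is fixed by the identity component of the centralizer of $\sigma$. When $\sigma$ is semisimple, this group contains $\mathrm{SO}(M)$.

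\begin{question}
Is every Tate class over a finite field motivated? The first case left open is that of a surface with two missing classes.
\end{question}

\end{document}
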